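# A polynomial rate of convergence to the Brownian sphere via labeled mobiles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a uniform planar $2p$-angulation with $n$ faces can be coupled with the Brownian sphere at expected Gromov–Hausdorff–Prokhorov distance $O(n^{-1/5000})$. No coupling does better than order $n^{-1/4}$. The proof couples mobiles with the Brownian snake, down to logarithmic scales in the case of quadrangulations. It then shows, by counting labeled maps with two and three faces, that a typical geodesic is well approximated by few chains of successors. The argument is effective and does not use the known convergence theorem.

## 1. Preliminaries

### 1.1. Introduction

Much of what is known about distances in random planar maps comes from the mobiles of Bouttier, Di Francesco and Guitter [1], which extend the well-labeled trees of [2, 3]. One labels the vertices by their distance from an origin and applies a local rule in each face. The result is a tree, and the map is rebuilt by linking each corner of this tree to its successor. The continuous version of this recipe defines the Brownian sphere [4, 5]. Le Gall [5] and Miermont [6] proved that it is the scaling limit of random quadrangulations, and [5] treats all $2p$-angulations.

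These proofs extract a subsequential limit and then identify it. They do not say how close a map with $n$ faces is to the limit. The difficulty is that the labels record only distances to the origin. Any other distance is an infimum over concatenations of arbitrarily many paths, and a small error on the labels is paid again at each concatenation.

### 1.2. Known results, aim of the paper

For a function $g$ on a circle, discrete or continuous, set
$$\delta_g(s,t)=g(s)+g(t)-2\max\Big(\min_{[s,t]}g,\ \min_{[t,s]}g\Big).$$
Let $X$ be a standard Brownian bridge on the circle of length 1. Given $X$, let $Z$ be the continuous centered Gaussian process that vanishes at the minimum of $X$ and has $\mathbb E(Z_s-Z_t)^2=\delta_X(s,t)$.

A *chain* from $s$ to $t$ is a sequence of *links* $(s_1,t_1),\dots,(s_k,t_k)$ with
$$\delta_X(s,s_1)=\delta_X(t_i,s_{i+1})=\delta_X(t_k,t)=0 .$$
Its cost is $\sum_i\delta_Z(s_i,t_i)$. Let $D_k(s,t)$ be the infimum of the costs of chains with at most $k$ links, and let $D=\inf_kD_k$. The *Brownian sphere* $\mathcal S$ is the quotient of the circle by $\{D=0\}$, with the metric $D$ and the image of Lebesgue measure. By Vervaat's theorem [7], this is the usual definition up to a rotation of time.

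Let $M_n$ be a uniform rooted planar map with $n$ faces, all of degree $2p$. We give its vertex set the graph distance $d$ and the uniform probability measure. Put
$$N=pn+1,\qquad r=\big(\tfrac49(p-1)N\big)^{1/4}.$$

The convergence of $r^{-1}M_n$ to $\mathcal S$ has been extended to many other families, for instance in [8–11]. To our knowledge, no rate of convergence for the whole metric space was known for any of them, quadrangulations included. We prove the following.

**Theorem 1.** *For each $p\ge2$ there is a constant $C$ such that, for every $n$, one can couple $M_n$ and $\mathcal S$ with*
$$\mathbb E\,d_{\rm GHP}(r^{-1}M_n,\mathcal S)\le C\,n^{-1/5000}.$$
*For $p=2$ the exponent can be taken to be $1/2300$. In every coupling, $d_{\rm GHP}(r^{-1}M_n,\mathcal S)\ge 1/(2r)$.*

The speed of convergence thus lies between two powers of $n$. We do not determine the optimal exponent.

Several ideas are borrowed.

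- The closest work is Miermont's [6]. He shows that, in a subsequential limit, few points of a geodesic send a separate geodesic to the origin. He uses his bijection with several sources [12] and the absence of shortcuts. Sect. 2.5 is a microscopic version of this idea, with an explicit exponent.
- The use of delays to single out points on geodesics comes from [12, 13].
- Turning an inequality between two metrics into an equality by re-rooting is Le Gall's idea [5].
- Strong approximation of random walks was applied to maps in [14], with another encoding, to compare distances up to polylogarithmic factors.

### 1.3. Plan of the paper

Sect. 2 is combinatorial and concerns quadrangulations only. It shows that charging a toll for each concatenation barely changes typical distances. Sect. 3 treats general $p$: it couples mobiles with $(X,Z)$ and proves Theorem 1. Sect. 4 lists some consequences, and Sect. 5 some remaining questions.

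Constants $c,C$ may depend on $p$. The letter $\Lambda$ denotes a power of $\log(n+2)$, times a constant, and may increase from line to line. An event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(n^{-K})$ for every $K$. All distances below have polynomially bounded second moments, so such complements can be ignored in expectations.

## 2. The case of quadrangulations

### 2.1. From maps to labeled maps

Let $Q$ be a planar quadrangulation with $n$ faces. Choose distinct vertices $x_1,\dots,x_k$, the *sources*, and integers $a_1,\dots,a_k$. Set $h_i=d(x_i,\cdot)+a_i$. Assume that for $i\ne j$ the function $h_i-h_j$ takes even values and $|a_i-a_j|<d(x_i,x_j)$. Label the vertices by $\ell=\min_ih_i$. In each face, join the two corners that are followed clockwise by a smaller label. This is the mobile rule of [1], with the two-valent unlabeled vertices erased.

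By [12], the $n$ new edges form a planar map on the vertices other than the sources. It has $k$ faces $F_1,\dots,F_k$, with $x_i\in F_i$, and labels vary by at most 1 along its edges. This labeled map determines $Q$, the sources and the $a_i$. The edges of $Q$ link each corner of $F_i$ to its *successor*, which is the next corner around $F_i$ with a smaller label, or $x_i$ if there is none.

Following successors gives the first two of the following facts. The third is clear from the rule.

- **(B1)** If $v$ is incident to $F_i$, then $\ell(v)=h_i(v)$. If $v$ has a neighbor in $Q$ with a smaller label, at which only $h_i$ attains the minimum, then $v$ is incident to $F_i$.
- **(B2)** Two corners $s,t$ of the same face are at distance at most $\delta_\ell(s,t)+2$ in $Q$.
- **(B3)** The ends of an edge of the labeled map are at distance at most 2 in $Q$.

With a single source $o$, the labeled map is a tree. It is a uniform labeled plane tree when $Q$ and $o$ are uniform.

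Fix $\lambda\ge2$. The *toll distance* $d^\lambda$ is the shortest-path distance on the vertices of $Q$ for two kinds of connections:

- each edge of $Q$, with length $1+\lambda$;
- each pair $(s,t)$ of corners of the tree of $o$, with length $\delta_\ell(s,t)+\lambda$.

By (B2), $d\le d^\lambda\le(1+\lambda)d$. This section proves that the lower bound is nearly sharp.

**Proposition 2.** *Let $Q$ be uniform, and let $o,x,y$ be independent uniform vertices. Then*
$$\mathbb E\big[d^\lambda(x,y)-d(x,y)\big]\le\lambda\Lambda\,n^{1/4-1/252}.$$

### 2.2. Generating functions

A *Boltzmann tree* takes each labeled plane tree with $m$ edges and a given root label with probability $\frac12\,12^{-m}$. The generating function of trees with root label $j$ and positive lab. obeys the mobile recursion $R_j=1/(1-g(R_{j-1}+R_j+R_{j+1}))$, with $R_0=0$. Its solution [15] at $g=1/12$ shows that a Boltzmann tree with root label $j$ has only positive labels with probability
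$$\rho_j=\frac{j(j+3)}{(j+1)(j+2)}. \tag{2.1}$$
In particular, its labels go $h$ or more below the root label with probability $1-\rho_h\le2/h^2$.

The size of a forest is given by a first passage time of the simple random walk. Hence $k$ independent trees have $m$ edges in total with probability at most
$$Ck(2m+k)^{-3/2}e^{-ck^2/(2m+k)}\le C/k^2. \tag{2.2}$$
A single tree has $n$ edges with probability of order $n^{-3/2}$.

Let $S$ be a walk from 0 with uniform steps in $\{-1,0,1\}$, and let $\tau_b$ be its hitting time of $-b$. We use the standard bounds, uniform in $j$,
$$\sum_{l\le A}\mathbb P(S_l=j)\le C\sqrt A,\qquad \sum_{l\le A}\mathbb P\big(\min_{[0,l]}S\ge0\big)\le C\sqrt A,\qquad \sum_l\mathbb P(S_l=j,\ l<\tau_b)\le Cb. \tag{2.3}$$

A labeled map with several faces consists of a core, obtained by repeatedly erasing leaves, with one tree grafted in each corner of the core. Suppose that the core has a fixed shape with $L$ edges, so that there are $2L$ trees. Since $3^L\,2^{2L}\,12^{n-L}=12^n$, the number of such maps with $n$ edges is at most $12^n$ times a probability. In this probability the core carries independent steps of $S$, the trees are Boltzmann, and their total size must be $n-L$.

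There are of order $12^nn^{-5/2}$ rooted quadrangulations. Each has $n+2$ vertices and at most $4n$ rootings. This gives a counting rule.

**(C)** Suppose that certain marked configurations with $k$ sources inject into a family of $12^n\Sigma$ marked labeled maps. Then, for uniform $Q$ and uniform sources, the expected number of markings is at most $Cn^{7/2-k}\Sigma$.

### 2.3. Two sources: geodesics stay close to each other

Let $G_t=G_t(x,y)$ be the set of vertices at distance $t$ from $x$ on some geodesic from $x$ to $y$. We call $t$ their *level*, and set $G=\bigcup_tG_t$.

**Lemma 3.**

1. *W.o.p., $|G_t(x,y)|\le\log^2n$ for all $x,y,t$.*
2. *For uniform $x,y$, we have $\mathbb E\,d(x,y)\le Cn^{1/4}$. The expected number of levels $t$ with ${\rm diam}\,G_t>2h$ is at most $Cn^{1/4}h^{-1/2}$.*

*Proof.* For $0<t<d(x,y)$, take the sources $x,y$ with $a_x=-t$ and $a_y=t-d(x,y)$. Then $h_x+h_y\ge0$, and $G_t=\{h_x=h_y=0\}$.

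The core of the labeled map is a cycle. By (B1), its labels are non-negative and its vertices with label 0 are exactly those of $G_t$. Mark one such vertex $v$. By (C) and (2.2), the expected number of pairs $(t,v)$ for which the cycle has a property $\mathcal P$ is at most
$$C\sum_LL\,e^{-cL^2/n}\ \mathbb P\big(\min_{[0,L]}S\ge0,\ S_L=0,\ \mathcal P\big). \tag{2.4}$$

Cut the walk at its zeros into $j=|G_t|$ excursions. Let $e_l$ be the probability of a non-negative excursion of length $l$. Then $e_l\le Cl^{-3/2}$ and $\sum_le_l=2/3$.

The property $j>\log^2n$ therefore has probability at most $(2/3)^{\log^2n}$. Summing over the pairs $x,y$ gives the first statement.

The longest excursion has length at least $L/j$. With no condition $\mathcal P$, the probability in (2.4) is thus at most $CL^{-3/2}$, which bounds $\mathbb E\,d(x,y)$.

If ${\rm diam}\,G_t>2h$, then by (B3) the other excursions have total length more than $h$. One of them is then longer than $h/j$. The probability in (2.4) is at most
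$$C\sum_{j\ge2}j^2\,(j/L)^{3/2}(j/h)^{1/2}(2/3)^{j-2}\le CL^{-3/2}h^{-1/2}.$$
Summing over $L$ concludes the proof. ∎

### 2.4. One source: paths towards the origin

A geodesic to $o$ need not be a chain of successors, since it may change corners at each vertex. We show that these changes are cheap.

**Lemma 4.** *W.o.p., whenever $u'$ lies on a geodesic from $u$ to $o$,*
$$d^\lambda(u,u')\le d(u,u')+\lambda\Lambda\sqrt{d(u,u')}.$$

*Proof.* Root the tree of $o$ at a corner of $u$. The *depth* of a vertex $v$ is $\ell(u)-\ell(v)$. Let $V_j$ be the set of vertices other than $o$ that have depth $j$ and lie on a geodesic from $u$ to $o$. Let $T_j$ be the tree obtained by erasing the strict descendants of all vertices of depth $j$.

Take a corner of $T_j$ of depth $i<j$. The contour from this corner to its successor stays at depth at most $i$ until its last step, so it never enters the erased part. Every step of a geodesic to $o$ goes from a corner to its successor. Hence $V_j$ is contained in $T_j$ and is determined by $T_j$.

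**Few deep vertices.** Fix $h\ge1$ and put $w=\log^2n$. Call $v\in V_j$ *deep* if it has a descendant of depth $j+h$. For $0\le i<h$, call the block of depths $(ih,(i+1)h]$ *bad* if it contains some $j$ such that $|V_j|\le w$ and $V_j$ contains a deep vertex.

Suppose first that the tree is Boltzmann. Given $T_j$, the erased subtrees are independent Boltzmann trees. So block $i$ is bad with conditional probability at most $h\cdot w\cdot2/h^2$ given $T_{ih}$. Whether it is bad is determined by $T_{(i+2)h}$.

The number of bad blocks of each parity is therefore dominated by a binomial variable of mean at most $2w$. There are at most $40w$ bad blocks, except with probability $Ce^{-cw}$.

Conditioning on $n$ edges, and summing over root corners and over $h\le n$, costs only a polynomial factor. Together with Lemma 3, this gives the following w.o.p. For all $u$ and $h$, at most $40w$ of the first $h$ blocks contain a deep vertex.

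**Cost of a stretch without deep vertices.** Let $v_i,\dots,v_j$ be consecutive vertices of a geodesic from $u$ to $o$, none of them deep. Consider the contour arcs that go around their subtrees, and the arcs spanned by the edges of $Q$ that join them. The union of these arcs is connected, and the depth on it is less than $j+h$. Thus $\delta_\ell\le j-i+2h$ between a corner of $v_i$ and a corner of $v_j$.

Now take $h=\lceil\sqrt{d(u,u')}\rceil$ and a geodesic from $u$ to $u'$. Cross each maximal run of blocks without deep vertices by one connection, and use single edges elsewhere. There are at most $\Lambda$ runs and at most $\Lambda h$ single edges, which proves the lemma. ∎

### 2.5. Three sources: counting valleys

A *valley* is a vertex $v\in G(x,y)$, different from $x,y,o$, such that no neighbor of $v$ in $G$ is closer to $o$.

**Lemma 5.** *The expected number of valleys is at most $Cn^{5/21}$.*

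The point is that $5/21<1/4$. The proof takes up the rest of this subsection.

**Shape of the labeled map.** Given a valley $v$, take the sources $x,y,o$ with $h_x(v)=h_y(v)=h_o(v)=0$.

A neighbor of $v$ that is closer to $x$ lies in $G$. It is therefore farther from both $y$ and $o$. The same holds with $x$ and $y$ exchanged. It follows that a neighbor closer to $o$ is farther from both $x$ and $y$.

So no source lies on a geodesic from $v$ to another source, and the conditions of Sect. 2.1 hold. By (B1), $v$ is incident to all three faces.

The core thus consists of three paths from $v$ to a common endpoint. They separate $F_x$ from $F_y$, $F_x$ from $F_o$, and $F_y$ from $F_o$. Call their lengths $L_0,L_1,L_2$ and their label sequences $S^0,S^1,S^2$. One of the lengths may be zero, and there are two possible cyclic orders.

**Absence of shortcuts.** Since $v$ is on a geodesic from $x$ to $y$, any two vertices $w_1,w_2$ satisfy
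$$h_x(w_1)+d(w_1,w_2)+h_y(w_2)\ge0. \tag{2.5}$$
Taking $w_1=w_2$ on the first path gives $S^0\ge0$.

Let $\tau_b^i$ be the hitting time of $-b$ by $S^i$. Call an integer $b\ge2$ *open* if, for $i=1,2$, all trees grafted in $F_o$ along $S^i$ at times before $\tau^i_b$ have labels at least $-2b+2$.

Suppose that both paths reach $-b$, first at $w_1$ and $w_2$, and that $b$ is open. By (B2) in $F_o$, we get $d(w_1,w_2)\le2b-2$. But $h_x(w_1)=h_y(w_2)=-b$, which contradicts (2.5). So no $b$ reached by both paths is open.

**A renewal estimate.** Let $S^1,S^2$ now be independent infinite walks, with an independent Boltzmann tree attached at each time. This gives $v$ two trees instead of one. The extra tree can only close integers, so the constraint above still holds. Let $B$ be the first open integer. We claim that
$$\mathbb P(B>b)\le Cb^{-1/16}. \tag{2.6}$$

The function $\psi(j)=1/((j+1)(j+2))$ satisfies
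$$\psi(j)=\tfrac13\,\rho_j\big(\psi(j-1)+\psi(j)+\psi(j+1)\big)\qquad(j\ge1).$$
Let $\pi(t,b)$ be the probability that, for both walks, the trees at times in $[\tau^i_t,\tau^i_b)$ have labels at least $-2b+2$. Shift the labels by $2b-1$. Optional stopping gives
$$\pi(t,b)=\Big(\frac{\psi(2b-1-t)}{\psi(b-1)}\Big)^2=\Big(\frac{b(b+1)}{(2b-t)(2b-t+1)}\Big)^2 .$$
For $t\le b$, convexity then yields
$$\frac{\pi(t,b)}{\pi(0,b)}\le\Big(1-\frac t{2b}\Big)^{-4}\le1+\frac{15\,t}b .$$

If $t\le b$ is open, the trees before $\tau^i_t$ already meet the condition for $b$. The strong Markov property gives $\pi(0,b)=\mathbb E[\pi(B,b);B\le b]$. Hence
$$b\,\mathbb P(B>b)\le15\,\mathbb E[B;B\le b].$$
With $m(b)=\mathbb E\min(B,b)$, this reads
$$m(b+1)-m(b)=\mathbb P(B>b)\le\frac{15}{16}\,\frac{m(b)}b .$$
So $m(b)\le Cb^{15/16}$, and (2.6) follows.

**Summation.** Let $\Sigma_A$ be the contribution to the sum $\Sigma$ of rule (C) from cores with $A\le L_0+L_1+L_2<2A$. We bound it in two ways.

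First, keep only the conditions that $S^0\ge0$ and that the three walks end at the same label. By (2.3), summing over the lengths gives at most $CA^{3/2}$. By (2.2), the trees have the right total size with probability at most $CAn^{-3/2}$. Thus
$$\Sigma_A\le CA^{5/2}n^{-3/2}.$$

Second, put $b=\lceil A^{8/17}\rceil$ and distinguish two cases.

- If $L_1<\tau_b^1$ or $L_2<\tau_b^2$, then (2.3) bounds the sum over lengths by $CAb$.
- Otherwise $B>b$. Apply the strong Markov property at the times $\tau_b^i$, then (2.3) and (2.6). The sum is at most $CA^{3/2}b^{-1/16}$.

Both bounds are at most $CA^{25/17}$. They involve only the walks and the trees in $F_o$. At least $A$ trees lie in the other two faces, so by (2.2) the total size is right with conditional probability at most $C/A^2$. Thus
$$\Sigma_A\le CA^{-9/17}.$$

The two bounds on $\Sigma_A$ agree at $A=n^{51/103}$. Summing over dyadic $A$ gives $\Sigma\le Cn^{-27/103}$. By (C), the expected number of valleys is at most $Cn^{1/2-27/103}\le Cn^{5/21}$. ∎

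### 2.6. Proof of the toll estimate

Fix a geodesic $\gamma$ from $x$ to $y$ and an integer $h\ge1$. Call a level $t$ *marked* if $G_t$ contains a valley or one of $x,y,o$. Call it *thick* if ${\rm diam}\,G_t>2h$. Let $K$ and $\Theta$ be the numbers of marked and of thick levels.

Consider two consecutive marked levels. Let $t_-$ and $t_+$ be the first and last levels strictly between them that are not thick, and suppose that $t_-<t_+$.

From a vertex of $G$ at an unmarked level, some edge of $G$ leads closer to $o$, and it changes the level by $\pm1$. So from each $\gamma(t)$ with $t_-\le t\le t_+$ we can follow such edges until we first reach level $t_-$ or $t_+$.

The path from $\gamma(t_-)$ stops at level $t_-$, and the path from $\gamma(t_+)$ stops at level $t_+$. Hence for some $t$, the path from $\gamma(t)$ ends at a vertex $u\in G_{t_-}$ and the path from $\gamma(t+1)$ ends at a vertex $u'\in G_{t_+}$.

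Since these two levels are not thick, $u$ and $u'$ are within distance $2h$ of $\gamma(t_-)$ and $\gamma(t_+)$. Apply Lemma 4 to the pairs $(\gamma(t),u)$ and $(\gamma(t+1),u')$, and use $d^\lambda\le(1+\lambda)d$ for the remaining steps. This gives
$$d^\lambda(\gamma(t_-),\gamma(t_+))\le t_+-t_-+\lambda\Lambda\big(h+\sqrt{t_+-t_-}\big).$$

Every edge of $\gamma$ outside these intervals has an end at a marked or thick level. Summing and using the Cauchy–Schwarz inequality, we get w.o.p.
$$d^\lambda(x,y)-d(x,y)\le\lambda\Lambda\Big(Kh+\Theta+\sqrt{K\,d(x,y)}\Big).$$
Take $h=\lceil n^{1/126}\rceil$. By Lemmas 3 and 5, each of the three terms in parentheses has expectation at most $Cn^{31/126}=Cn^{1/4-1/252}$. This proves Proposition 2. ∎

## 3. General case: $2p$-angulations

### 3.1. From mobiles to paths

Give $M_n$ a uniform origin $o$. We write the associated mobile [1] as a uniform $p$-ary plane tree with $N$ nodes, following [16] and [9, Sect. 2.1]. Each internal node has children $1,\dots,p$.

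Given the tree, the label increments from a node to its children are independent for different nodes. For one node, they form a uniform bridge of length $p$ from 0 to 0 with steps at least $-1$. The increment to child $j$ is therefore bounded and centered, with variance
$$\sigma_j^2=\frac{2j(p-j)}{p+1}.$$

Number the nodes $0,\dots,N-1$ in depth-first order. Node $i$ has a label $\ell(i)$ and corresponds to a vertex $v(i)$ of the map. The bijection has the following properties.

- **(M1)** The leaves give each vertex other than $o$ exactly once, and $d(o,v(i))=\ell(i)-\min\ell+1$.
- **(M2)** $d(v(i),v(j))\le\delta_\ell(i,j)+2$.
- **(M3)** A node and its children give vertices of a common face. Its last child gives the same vertex as the node itself.

Let $W$ be the Łukasiewicz path of the tree. Thus $W(i)$ is the sum of $p-j$ over the steps from the root to node $i$, where $j$ is the rank of the child chosen at that step. Each step to a child other than the last increases $W$, so (M3) gives
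$$d(v(i),v(j))\le p\,(\delta_W(i,j)+1). \tag{3.1}$$

For $p=2$, the nodes are the corners of the tree of Sect. 2, with the root corner listed twice. In that case $W$ is the contour function of that tree.

### 3.2. Coupling with the Brownian snake

On the circle of length $N$, set
$$\xi(t)=\sqrt{(p-1)N}\,X(t/N),\qquad H=\xi-\min\xi,\qquad \zeta(t)=r\,Z(t/N).$$
Then $\zeta$ is Brownian motion with variance $2/3$ per unit length, indexed by the real tree coded by $\delta_\xi$. The function $H$ is the height in that tree. Gaussian tail bounds and chaining give, w.o.p. and for all $s,t$,
$$|\xi(s)-\xi(t)|\le\Lambda(1+|s-t|)^{1/2},\qquad|\zeta(s)-\zeta(t)|\le\Lambda(1+|s-t|)^{1/4}. \tag{3.2}$$

We use two strong approximation theorems.

- **Bridges** [17]. Let $Y$ count the successes in a uniform arrangement of $z$ successes among $N$ trials, with $|z-N/p|\le1$. One can couple $Y$ and $X$ so that $E=\sup_t|Y(t)-tz/N-p^{-1}\xi(t)|$ satisfies $\mathbb E\,e^{cE}\le Ce^{C\log^2N}$.
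- **Walks** [18]. The first $N$ partial sums of i.i.d. bounded centered variables can be coupled with a Brownian motion of the same variance so that the error exceeds $C\log N+a$ with probability at most $Ce^{-ca}$.

The second result extends to independent variables drawn from finitely many such laws, with the Brownian motion read at the cumulated variance. To see this, cut the Brownian motion into increments and group them according to the law.

**Proposition 6.** *There is a coupling of the mobile with $(X,Z)$ such that, after an integer rotation of time, w.o.p. and for all $t$,*
$$|W(\lfloor t\rfloor)-H(t)|\le\Lambda,\qquad|\ell(\lfloor t\rfloor)-\zeta(t)|\le\varepsilon .$$
*Here $\varepsilon=\Lambda$ if $p=2$, and $\varepsilon=\Lambda n^{1/8}$ if $p>2$.*

*Proof.* **The trees.** By the cycle lemma, $W$ is the bridge $pY(t)-t$, with $z=n$, shifted cyclically to start at its first minimum. The theorem on bridges gives the first bound, with an error that we call $\Delta$. Off this event we sample the labels independently of $Z$.

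**Disjoint branches.** At each internal node, choose a child with the largest subtree and call it heavy. This splits the tree into heavy paths, each ending at a leaf. Any ancestral line meets $O(\log n)$ of them.

For a heavy path $P$, let $a_P$ and $b_P$ be the values of $W$ at its first and last nodes, and let $s_P$ be the time of its leaf. Let $I_P$ be the part of the ancestral line of $s_P$, in the real tree, between the heights $a_P+\Delta$ and $b_P-\Delta$. It may be empty.

These segments have disjoint interiors. Indeed, take two heavy paths $P,P'$. At the node where their leaves separate, one of the two children is not heavy, say the one leading to $s_{P'}$. Then $a_{P'}$ is at least the minimum of $W$ between $s_P$ and $s_{P'}$. So $I_{P'}$ lies above the branch point of $s_P$ and $s_{P'}$ in the real tree.

Given the two trees, the increments of $\zeta$ along the segments $I_P$ are therefore independent Brownian motions. Extend them independently to all positive times.

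Use the theorem on walks to construct, from the motion attached to $P$, the label increments along $P$. Then sample the increments to the other children from their conditional law. Given the trees, the labels have the required distribution.

**The error.** Let node $t$ leave the successive heavy paths $P_1,\dots,P_q$ of its ancestral line at the nodes $e_1,\dots,e_q=t$. Up to $O(\log n)$, the label $\ell(t)$ is the sum of the increments along these $q$ pieces.

The ancestral line of $t$ in the real tree contains each $I_{P_i}$ up to the height $W(e_i)-\Delta$. The rest of this line has length $O(\Delta\log n)$, so it contributes at most $\Lambda$ to $\zeta(t)$ w.o.p.

On each piece, the discrete and continuous increments are thus read from the same Brownian motion, up to an error $\Lambda$. The two variances at which it is read differ by $O(\Delta)$ plus
$$\sum\big(\sigma_j^2-\tfrac23(p-j)\big), \tag{3.3}$$
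where the sum is over the steps of the piece.

For $p=2$, every term of (3.3) vanishes, and we are done. For $p>2$, the terms have mean zero when $j$ is uniform in $\{1,\dots,p\}$.

Our tree is a critical Galton–Watson tree conditioned on an event of polynomial probability. Before conditioning, the expected number of nodes with a given sequence of $g$ ranks is $p^{-g}$. Hoeffding's inequality therefore shows that w.o.p., along every ancestral line of length $g$, the sum (3.3) and the difference $W-g(p-1)/2$ are at most $\Lambda\sqrt g$ in absolute value.

Since $W\le\Lambda\sqrt n$, we get $g\le\Lambda\sqrt n$. So (3.3) is at most $\Lambda n^{1/4}$ on every piece. The resulting Brownian increments are at most $\Lambda n^{1/8}$ w.o.p. Finally, (3.2) extends the bound to non-integer times. ∎

### 3.3. Comparison of distances

The quantities $D_k$ and $D$ are now read in the rotated time. This changes neither $\mathcal S$ nor their law at independent uniform times.

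The tree has $N_0=(p-1)n+1$ leaves. For $s\in(0,1]$, let $v_s$ be the vertex given by the leaf of rank $\lceil sN_0\rceil$, and set
$$d_n(s,t)=d(v_s,v_t)/r .$$
There are $((p-1)i-W(i))/p$ leaves before time $i$. The leaf of $v_s$ is therefore visited within time $\Lambda\sqrt n$ of $sN$. By (M2) and (3.2), this shift changes rescaled distances by at most $\Lambda n^{-1/8}$.

**From continuous to discrete chains.** By (M2), each link of a chain can be followed in the map with an extra length $C\varepsilon$. At a junction we have $\delta_\xi=0$, hence $\delta_W\le\Lambda$, and (3.1) shows that the junction costs at most $\Lambda$. So w.o.p., for all $s,t,k$,
$$d_n(s,t)\le D_k(s,t)+k\Lambda n^{-1/8}. \tag{3.4}$$

**From discrete to continuous chains, for $p=2$.** We first show the following. W.o.p., any two integer times $s,t$ with $\delta_\xi(s,t)\le\Lambda$ are joined by a chain of at most $\Lambda$ links, each spanning a time at most 1.

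Say that the arc $[s,t]$ attains the maximum in the definition of $\delta_\xi$, and let $s^*$ be the time of the minimum of $\xi$ on it. Start from $s_0=s$. Let $m_j$ be the minimum of $\xi$ on $[s_j,s_j+1]$, attained at $s_j'$. Let $s_{j+1}$ be the first time at or after $s_j+1$ at which $\xi=m_j$.

Then $\delta_\xi(s_j',s_{j+1})=0$, so the pairs $(s_j,s_j')$ are successive links. As long as $s_j+1\le s^*$, we have $s_{j+1}\le s^*$. The procedure therefore stops within time 1 of $s^*$, and the drops $\xi(s_j)-m_j$ made before it stops add up to at most $\delta_\xi(s,t)$.

For Brownian motion these drops are i.i.d. and positive. The first $J$ of them add up to less than $cJ$ with probability at most $e^{-cJ}$. On an arc of length $N-1$, the bridge has density at most $\sqrt N$ with respect to Brownian motion. So w.o.p. the procedure takes at most $\Lambda$ steps. The same argument, run backwards from $t$, completes the chain.

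Two corners of the same vertex have $\delta_W=0$, hence $\delta_\xi\le\Lambda$. By (3.2), they are joined by at most $\Lambda$ links of total $\delta_\zeta$-cost at most $\Lambda$.

Now take a route that is optimal for $d^\lambda(v_s,v_t)$. We may assume that it uses only pairs of corners. Indeed, an edge not incident to $o$ is a pair with $\delta_\ell=1$, and a passage through $o$ can be replaced by a pair with $\delta_\ell=0$. Since the diameter is at most $\Lambda r$ by (M1), the route has at most $\Lambda r$ connections.

Turn each connection into a link, at an extra cost $C\varepsilon\le\Lambda$, and join consecutive links as above. If $\lambda$ is a large enough power of $\log n$, the tolls pay for all these errors. So w.o.p., for some $k_n\le\Lambda n^{1/4}$ and all $s,t$,
$$D_{k_n}(s,t)\le d^\lambda(v_s,v_t)/r+\Lambda n^{-1/8}. \tag{3.5}$$

**Re-rooting.** Let $U,U'$ be independent uniform times, and let $\mu=\mathbb E[Z_U-\min Z]$. Up to a total variation error $O(1/n)$, both $(v_U,v_{U'})$ and $(o,v_U)$ are pairs of independent uniform vertices of $M_n$. By (M1) and Proposition 6, for every $p$,
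$$|\mathbb E\,d_n(U,U')-\mu|\le\Lambda n^{-1/8}. \tag{3.6}$$

### 3.4. Proof of Theorem 1

**Chains in the Brownian sphere.** Take $p=2$. Proposition 2, together with (3.5) and (3.6), gives
$$\mathbb E\,D_{k_n}(U,U')\le\mu+\Lambda n^{-1/252}.$$
Conversely, letting $n\to\infty$ in (3.4) and (3.6) with $k$ fixed gives $\mathbb E\,D_k(U,U')\ge\mu$. As $D_k$ decreases to $D$, we conclude that
$$\mathbb E\,D(U,U')=\mu,\qquad\mathbb E\big[D_k(U,U')-D(U,U')\big]\le k^{-1/63+o(1)}. \tag{3.7}$$
This statement concerns $\mathcal S$ alone, so we may use it for every $p$.

**Typical distances.** Let $\Phi=d_n-D$. By (3.4) and (3.7), with $k=\lceil n^{63/512}\rceil$,
$$\mathbb E\,\Phi(U,U')_+\le k^{-1/63+o(1)}+k\Lambda n^{-1/8}\le n^{-1/512+o(1)}.$$
By (3.6) and (3.7), the mean of $\Phi(U,U')$ is at most $\Lambda n^{-1/8}$ in absolute value. The negative part therefore obeys the same bound.

For $p=2$, Proposition 2 and (3.5) bound the negative part directly by $\Lambda n^{-1/252}$, and the mean then controls the positive part. Thus
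$$\mathbb E\,|\Phi(U,U')|\le n^{-\kappa+o(1)},\qquad \kappa=\tfrac1{252}\ \ (p=2),\qquad\kappa=\tfrac1{512}\ \ (p>2). \tag{3.8}$$

**All distances.** By (3.2) and (3.4), w.o.p. both $d_n(s,t)$ and $D(s,t)$ are at most $\Lambda(|s-t|^{1/4}+n^{-1/8})$.

Let $\eta=\sup|\Phi|$. If $\eta$ exceeds a suitable $\Lambda n^{-1/8}$, the triangle inequality shows that $|\Phi|\ge\eta/2$ on a subset of $[0,1]^2$ of area at least $(\eta/\Lambda)^8$. Hence
$$\eta\le\Lambda n^{-1/8}+\Lambda\Big(\iint|\Phi|\Big)^{1/9}.$$
By (3.8) and Jensen's inequality, $\mathbb E\,\eta\le n^{-\kappa/9+o(1)}$.

Match $v_s$ with the point of $\mathcal S$ at time $s$, and match $o$ as one of its neighbors. This correspondence has distortion at most $\eta+2/r$. Lebesgue measure couples the two probability measures on it, up to a mass $O(1/n)$. So $d_{\rm GHP}\le C(\eta+1/r)$.

Since $9\cdot252<2300$ and $9\cdot512<5000$, the upper bounds follow.

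**Lower bound.** Suppose that a correspondence had distortion less than $1/r$. The sets matched with distinct vertices would be at positive distance from each other, and finitely many of them would cover $\mathcal S$. This is impossible, because $\mathcal S$ is a continuous image of the circle and so is connected. ∎

## 4. Some consequences of interest

### 4.1. Distances between finitely many vertices

Take $k$ independent uniform vertices of $M_n$. By (3.8), their rescaled distance matrix is within $L^1$ Wasserstein distance $k^2n^{-\kappa+o(1)}$ of that of $k$ uniform points of $\mathcal S$.

### 4.2. Diameter

The diameter is a Lipschitz function for the Gromov–Hausdorff distance. Therefore
$$\mathbb E\,{\rm diam}\,M_n=r\,\big(\mathbb E\,{\rm diam}\,\mathcal S+O(n^{-1/5000})\big).$$
The same argument applies to any other such function, for instance the radius.

### 4.3. Distances to the origin

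For quadrangulations, Proposition 6 and (M1) give more. W.o.p., all graph distances to the origin agree with their continuous counterparts $\zeta-\min\zeta$ up to a power of $\log n$. This is optimal up to the logarithms, since graph distances are integers.

## 5. Conclusion

We have shown that the convergence of $2p$-angulations to the Brownian sphere takes place at a polynomial speed. The proof starts from the definition of $\mathcal S$ and from the bijections, so it also gives a new derivation of the convergence in [5, 6] for these maps. Two questions remain.

**The optimal exponent.** We made no attempt to optimize. The estimate (2.6) uses only one family of shortcuts, and passing from typical distances to all distances costs a factor 9. We do not know whether the lower bound of order $n^{-1/4}$ is sharp.

**Other families of maps.** Once (3.7) is known, the argument uses only (3.4) and (3.6). Any family that satisfies these two estimates with polynomial errors, and whose volume measure is parametrized as in Sect. 3.3, converges at a polynomial rate. Checking them for triangulations requires an analogue of Proposition 6 for the mobiles with flagged edges of [1].
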